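\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bs}{\backslash}
\newcommand{\br}{m^{\mathrm{BR}}}
\newcommand{\bms}{m^{\mathrm{BMS}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Weyl's Law for Kleinian Sphere Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
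A circle packing carries a natural Laplacian, obtained by adding the Dirichlet energies of its circles with the radii as weights. Kajino found the asymptotics of its eigenvalues for the Apollonian gasket and for two further families of Kleinian groups. We prove Weyl's law for every geometrically finite Kleinian sphere packing, in every dimension. We also show that the eigenfunctions equidistribute on average with respect to the Patterson--Sullivan measure. Both results follow from a limit theorem for eigenvalue counts in small windows, which rests on the equidistribution of expanding horospheres. For an arbitrary bounded packing we determine the eigenvalue counting function up to constant factors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and the statement of results}
A sphere packing fills space with disjoint round balls and leaves a fractal behind. The Apollonian gasket is the classical example. Soddy's sphere packing and the round Sierpi\'nski carpets are others.

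Let $d\ge2$. By a \emph{packing} we mean a family $\cP$ of at least three pairwise disjoint open round balls in $\RR^d\cup\{\infty\}$ whose residual set $K$, the complement of their union, has Lebesgue measure zero. A member of $\cP$ is thus a Euclidean ball, the exterior of one, or a half-space. We call $\cP$ \emph{bounded} if some member contains $\infty$. We call it \emph{Kleinian} if $K$ is the limit set $\Lambda$ of a geometrically finite group $\Gamma$ of M\"obius transformations. In that case $\delta$ denotes the Hausdorff dimension of $\Lambda$, and $w$ the Patterson--Sullivan measure in the Euclidean coordinate (see Section \ref{measures}).

Oh and Shah \cite{OS12} proved that in a bounded Kleinian circle packing, the number of circles of radius at least $\ell$ in a region $E$ with $w(\partial E)=0$ is asymptotic to a constant times $w(E)\ell^{-\delta}$. This paper is about the spectral counterpart of their theorem.

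For a member $B$ other than a half-space, let $r_B$ be the radius of the sphere $\partial B$, let $\sigma_B$ be its surface measure, and let $\nabla_B$ be the gradient along it. Summing over these members, put
\begin{equation}\label{form}
\mu:=\sum_B r_B\,\sigma_B,\qquad \cE(u):=\sum_B r_B\int_{\partial B}|\nabla_Bu|^2\,d\sigma_B .
\end{equation}
Let $\Pi$ be the union of the hyperplanes that bound half-spaces of $\cP$. It is empty if $\cP$ is bounded. Let $U$ be a bounded, relatively open subset of $K\cap\RR^d$. On the Lipschitz functions with compact support in $U\setminus\Pi$, the form $\cE$ is closable in $L^2(U,\mu)$. Its closure defines a self-adjoint operator $L_U\ge0$, the \emph{Laplacian on $U$}. We shall see that its spectrum is discrete, and we write
$$N(U,\lambda):=\#\{\text{eigenvalues of $L_U$ less than }\lambda\},$$
counted with multiplicity. For a bounded packing one may take $U=K$.

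The weights in \eqref{form} are dictated by the geometry. On the Apollonian gasket, $\cE$ is essentially the only strongly local regular Dirichlet form for which the coordinate functions are harmonic. Teplyaev \cite{Te04} observed that such a form exists, and Kajino identified it and proved its uniqueness \cite[Section 3]{Ka21}. The coordinates are in fact harmonic for every packing. Indeed, if a Lipschitz function $v$ is compactly supported away from the closures of the unbounded members, then integration by parts gives $\cE(x_i,v)=(d-1)\sum_B\int_B\partial_iv\,dx=0$.

Kajino discovered that this Laplacian obeys a law of the same shape as that of Oh and Shah. Below, $\cH^\delta$ is Hausdorff measure.

\begin{thm}[Kajino, see {\cite[Section 4]{Ka21}}]\label{kajino}
There is a constant $c_{\rm AG}\in(0,\infty)$ such that, if $U$ is the Apollonian gasket between three mutually tangent disks with its three vertices removed, then
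$$\lim_{\lambda\to\infty}\lambda^{-\delta/2}N(U,\lambda)=c_{\rm AG}\,\cH^\delta(U).$$
\end{thm}

Kajino expected the law to extend to other self-conformal circle packings. He confirmed this for two further families \cite[Section 5]{Ka21}: the double cusp groups on the boundary of Maskit's embedding, and an explicit sequence of groups whose limit sets are round Sierpi\'nski carpets. To our knowledge no other case has been treated, and none at all with $d\ge3$.

\begin{que}\label{question}
Does Weyl's law hold for every Kleinian packing?
\end{que}

We answer this question affirmatively. To describe the constant we need some terminology. Let $G$ be the group of all M\"obius transformations of $\RR^d\cup\{\infty\}$, and let
$$n_z(x)=x+z,\qquad a_t(x)=e^{-t}x,\qquad M=O(d),\qquad Q_R=(-R/2,R/2)^d .$$
For an open set $V\subset\RR^d$ we write $N_\cP(V,\lambda)$ for $N(V\cap K,\lambda)$. The \emph{window count} of a Kleinian packing is the function
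\begin{equation}\label{defF}
F_R(g):=\int_M N_{g^{-1}\cP}(kQ_R,1)\,dk,\qquad g\in G,
\end{equation}
where $dk$ is the Haar probability measure. It descends to $\Gamma\bs G/M$. This space carries the Burger--Roblin measure $\br$ and the Bowen--Margulis--Sullivan measure $\bms$, the latter of finite total mass $|\bms|$.

\begin{thm}[Weyl's law]\label{weyl}
Let $\cP$ be a Kleinian packing in dimension $d\geq2$. The limit
$$c:=\lim_{R\to\infty}\frac{\br(F_R)}{R^d\,|\bms|}$$
exists, and $0<c<\infty$. For every bounded, relatively open $U\subset\Lambda\cap\RR^d$ whose boundary in $\Lambda$ is $w$-null,
$$\lim_{\lambda\to\infty}\lambda^{-\delta/2}N(U,\lambda)=c\,w(U).$$
If $\Gamma$ has no cusp of rank $d$, the right side equals $c'\,\cH^\delta(U)$, where $c'\in(0,\infty)$ depends only on the M\"obius equivalence class of $\cP$.
\end{thm}

If $\Gamma$ has a cusp of rank $d$, then $\cH^\delta(\Lambda)=0$. So the law holds in Kajino's form exactly when there is no such cusp, and in general $w$ has to replace $\cH^\delta$.

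\begin{thm}[distribution of eigenfunctions]\label{eigen}
Let $\cP$ be a bounded Kleinian packing. Let $\varphi_1,\varphi_2,\dots$ be a real orthonormal basis of eigenfunctions of $L_\Lambda$, with eigenvalues $\lambda_1,\lambda_2,\dots$. For every continuous function $f$ on $\Lambda$,
$$\lim_{\lambda\to\infty}\frac1{N(\Lambda,\lambda)}\sum_{\lambda_j<\lambda}\int f\varphi_j^2\,d\mu=\frac1{w(\Lambda)}\int f\,dw .$$
\end{thm}

Each measure $\varphi_j^2\mu$ is carried by the spheres of the packing, while the limit gives these spheres no mass (Lemma \ref{null}).

Without any symmetry, we can still find the order of growth. Let $A[\ell]$ denote the open $\ell$-neighborhood of a set $A$ in $\RR^d$.

\begin{thm}[arbitrary packings]\label{general}
Let $\cP$ be any bounded packing, and let $r_0$ be the radius of its outer sphere. For $0<\ell\le r_0$,
$$N(K,\ell^{-2})\asymp \ell^{-d}\,|K[\ell]|,$$
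with implied constants that depend only on $d$.
\end{thm}

In particular, the upper and lower limits of $2\log N(K,\lambda)/\log\lambda$ are the upper and lower Minkowski dimensions of $K$.

The dynamical statement behind Theorems \ref{weyl} and \ref{eigen} is the following.

\begin{thm}[convergence of window counts]\label{window}
Let $\cP$ be a Kleinian packing. Then $\br(F_R)<\infty$ for every $R>0$. For all $R$ outside a countable set, and every bounded Borel set $E\subset\RR^d$ with $w(\partial E)=0$,
$$\lim_{t\to\infty}e^{(d-\delta)t}\int_EF_R(n_za_t)\,dz=\frac{\br(F_R)\,w(E)}{|\bms|}.$$
\end{thm}

\begin{remark}
We obtain neither a rate of convergence in Theorem \ref{weyl} nor a closed form for $c$.
\end{remark}

\subsection{An outline of the method}
Our starting point is the idea that Zhang \cite{Zh17} used to find the pair correlation of the centers in an Apollonian gasket. Magnifying $\cP$ by the factor $e^t$ around a point $z$ produces the packing $(n_za_t)^{-1}\cP$. Any statistic of the magnified picture is therefore a function on $\Gamma\bs G$, and its average over $z$ is an integral over an expanding horosphere. Such functions are neither continuous nor compactly supported. Zhang handles this by dominating them with one function whose averages are under control. Section \ref{equi} follows this scheme.

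Three new difficulties arise when points are replaced by eigenvalues.

First, an eigenvalue depends on the whole packing, so $N(U,\lambda)$ is not a local statistic. We cut $U$ along a grid of mesh $R\lambda^{-1/2}$ and average over all positions of the grid. The walls then have a relative cost $O(R^{-2/3})$, however they meet the fractal (Proposition \ref{slide}).

Second, the weights in a magnified packing can be arbitrarily small and arbitrarily large. We show that the eigenvalue count in a window is nevertheless bounded, uniformly over all packings (Proposition \ref{upper}). This provides the domination.

Third, we cannot locate the discontinuities of $F_R$. Instead we use monotonicity in $R$ to show that they form a null set for all but countably many $R$.

\subsection{A note on earlier work}
Berry \cite{Be79} proposed that the eigenvalues of a fractal resonator should be governed by its Hausdorff dimension and measure. For the standard Laplacians on finitely ramified self-similar sets, Kigami and Lapidus \cite{KL93} showed that the exponent is in general a different one, and that the coefficient may oscillate. Theorem \ref{weyl} gives a large class of fractals for which the exponent and the measure are the ones Berry proposed.

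The closest earlier work is that of Kajino, surveyed in \cite{Ka21,Ka20}. He decomposes the fractal into cells and applies Kesten's renewal theorem to an associated Markov chain. This calls for an explicit decomposition for each group, and our argument needs none. Circle counting has long been available for general groups, through the work of Kontorovich and Oh \cite{KO11} and Oh and Shah \cite{OS12}. See \cite{Ed26} for recent error terms.

Several of our tools are borrowed. The radial extension in Lemma \ref{ext} is the one used by Kajino for circles \cite{Ka21}. Lemma \ref{ims} is the IMS localization formula \cite{CFKS87}. Averaging over a sliding grid is a standard device in mathematical physics, as in \cite{CLY88}. The horoball count in Lemma \ref{tight} goes back to Sullivan \cite{Su84} and to Stratmann and Velani \cite{SV95}. The proof of Theorem \ref{eigen} uses a convexity argument of Berezin's type.

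\subsection{The plan of the paper}
Section \ref{hyp} collects facts on Kleinian groups. Section \ref{setup} contains the analysis of the form \eqref{form} and the basic properties of $F_R$. Section \ref{measures} introduces the conformal measures. Theorem \ref{window} is proved in Section \ref{equi}, and Theorems \ref{weyl}, \ref{eigen} and \ref{general} in Section \ref{final}.

\subsection{Notation}
We write $f\ll g$ or $f=O(g)$ when $|f|\le Cg$ for a constant $C$, and $f\asymp g$ when the bound holds in both directions. Outside Sections \ref{hyp} and \ref{equi}, implied constants depend only on $d$ and on any subscripts. The Lebesgue measure of $A$ is $|A|$, and $D(x,r)$ is an open Euclidean ball. The norm of $L^2(\mu)$ is $\|\cdot\|$. Functions are real-valued.

\section{Hyperbolic space and Kleinian groups}\label{hyp}

The group $G$ acts by isometries on the upper half-space $\HH=\RR^d\times(0,\infty)$. The stabilizer of the downward unit vector at $o=(0,1)$ is $M$, so $G/M$ is the unit tangent bundle. The vector $gM$ is based at $go$, and its geodesic runs from $g\infty$ to $g0$. Right multiplication by $a_t$ is the geodesic flow. The vectors $n_za_tM$, $z\in\RR^d$, form an expanding horosphere, and $n_za_to=(z,e^{-t})$.

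Let $\cP$ be a Kleinian packing. Its members are the components of the complement of $\Lambda$, so $\Gamma$ permutes them. Geometric finiteness is meant in the sense of Bowditch \cite{Bo93}, so $\Gamma$ is finitely generated. By Selberg's lemma we may pass to a subgroup of finite index, which has the same limit set. We thus assume throughout that $\Gamma$ is torsion-free and preserves orientation. We use three known facts.

\begin{enumerate}
\item[(G1)] The number $\delta$ is the critical exponent of $\Gamma$, it is less than $d$, and
$$\#\{\gamma\in\Gamma:\dist_\HH(o,\gamma o)\le s\}\ll_\Gamma e^{\delta s}\qquad(s\ge0).$$
See \cite{Su79,Su84,Tu84}.
\item[(G2)] We have $\delta>d/2$. Since $\Lambda$ contains a sphere, $\delta\ge d-1$, which suffices for $d\ge3$. For $d=2$ we use the theorem of Bishop and Jones \cite{BJ97}: the limit set of a finitely generated Kleinian group is totally disconnected, a circle, or of dimension greater than $1$.
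\item[(G3)] There is a $\Gamma$-invariant family of disjoint open horoballs $H_p$, one at each parabolic fixed point $p$, with the following property \cite{Bo93}. Let $H_p(T)\subset H_p$ be the horoball at depth $T$, and let $\cC_\rho$ be the closed $\rho$-neighborhood of the convex hull of $\Lambda$. Then $\Gamma$ acts cocompactly on
$$\cC_{\rho,T}:=\cC_\rho\setminus\bigcup_pH_p(T)$$
for all $\rho,T\ge0$.
\end{enumerate}

For $p\ne\infty$ let $s_p$ be the Euclidean diameter of $H_p$. Then
\begin{equation}\label{horo}
H_p(T)=\{(z,y):|z-p|^2<y(e^{-T}s_p-y)\},
\end{equation}
and disjointness gives $|p-q|^2\ge s_ps_q$ for $p\ne q$.

\section{Setup of the problem}\label{setup}

In Sections \ref{counting} and \ref{uniform} the packing $\cP$ is arbitrary.

\subsection{The counting function}\label{counting}
A bounded set meets only finitely many spheres of radius at least $1$, because the members are disjoint. Also $r_B\sigma_B(\partial B)=d|B|$ for a bounded member $B$. Hence $\mu$ is finite on bounded sets.

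Two distinct spheres of $\cP$ share at most one point, so $L^2(\mu)$ is the direct sum of the spaces $L^2(r_B\sigma_B)$. The form $\cE$ is a restriction of the direct sum of the Dirichlet forms of the spheres. It is therefore closable.

For an open set $V\subset\RR^d$, let $\cD(V)$ be the space of Lipschitz functions on $\RR^d$ with compact support in $V\setminus\Pi$. Their restrictions to $K$ form the core used to define $L_{V\cap K}$. Put
$$q_\lambda(u):=\cE(u)-\lambda\|u\|^2 .$$
For bounded $V$, the variational principle shows that the rank of the spectral projection of $L_{V\cap K}$ onto $[0,\lambda)$ is
\begin{equation}\label{var}
N_\cP(V,\lambda)=\sup\{\dim Y: Y\subset\cD(V)\text{ a subspace on which $q_\lambda$ is negative definite}\}.
\end{equation}
We omit $\cP$ when it is clear. The quantity \eqref{var} increases with $V\cap K$ and with $\lambda$. It vanishes if $V\cap K=\emptyset$, and it is additive over disjoint open sets. If $h$ is a similarity of ratio $\rho$, it multiplies $\mu$ by $\rho^d$ and $\cE$ by $\rho^{d-2}$, so
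\begin{equation}\label{scale}
N_{h\cP}(hV,\rho^{-2}\lambda)=N_\cP(V,\lambda).
\end{equation}

\begin{lem}\label{ims}
Let $V$ be bounded and open. Let $\chi_i$ be finitely many smooth functions, supported in open sets $V_i$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le b$ on $V$. Then
$$N(V,\lambda-b)\le\sum_iN(V\cap V_i,\lambda).$$
\end{lem}

\begin{proof}
Let $u\in\cD(V)$. On each sphere we have
$$\sum_i|\nabla_B(\chi_iu)|^2=|\nabla_Bu|^2+u^2\sum_i|\nabla_B\chi_i|^2 .$$
Hence $\sum_iq_\lambda(\chi_iu)\le q_{\lambda-b}(u)$. So $u\mapsto(\chi_iu)_i$ embeds any negative definite subspace for $q_{\lambda-b}$ as a negative definite subspace of $\bigoplus_i(\cD(V\cap V_i),q_\lambda)$. The negative index of a direct sum is the sum of the negative indices.
\end{proof}

The next lemma compares nearby packings.

\begin{lem}\label{perturb}
Let $A\subset\RR^d\setminus\Pi$ be compact and let $s>1$. If $h\in G$ is close enough to the identity, then for all open $V\subset A$ and all $\lambda>0$,
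$$N_\cP(V,\lambda/s)\le N_{h\cP}(hV,\lambda)\le N_\cP(V,s\lambda).$$
\end{lem}

\begin{proof}
The spheres that meet $A$ have bounded radii. So they lie, together with $A$, in a closed Euclidean ball $A'$. Let $\theta=s^{1/(2d)}$. If $h$ is close to the identity, then it has no pole in $A'$, and $\theta^{-1}\le|h'|\le\theta$ there.

Each sphere meeting $A$ is then mapped to a Euclidean sphere, and a comparison of areas shows that its radius changes by a factor in $[\theta^{-1},\theta]$. In particular no hyperplane of $h\cP$ meets $hA$. The map $u\mapsto u\circ h^{-1}$ is a bijection between the two spaces of test functions. It changes each term of $\|u\|^2$ and of $\cE(u)$ by a factor in $[\theta^{-d},\theta^d]$. Now apply \eqref{var}.
\end{proof}

\subsection{A bound valid for every packing}\label{uniform}
Write $\cE_B(u)$ for the term of $\cE(u)$ that belongs to $B$, and $u_B$ for the mean of $u$ over $\partial B$.

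\begin{lem}\label{ext}
There is a linear map $u\mapsto\tilde u$ from $\cD(\RR^d)$ to the Lipschitz functions on $\RR^d$ such that
$$\int_{\RR^d}|\nabla\tilde u|^2\,dx\ll\cE(u),$$
and such that the mean of $\tilde u$ over each bounded member $B$ is $u_B$.
\end{lem}

\begin{proof}
Put $\tilde u=u$ on $K$ and $\tilde u=0$ on the half-spaces of $\cP$. For any other member $B$, let $x_B$ be the center of $\partial B$, and let $f(\theta)=u(x_B+r_B\theta)-u_B$ for $\theta\in S^{d-1}$. On $B$ define
$$\tilde u(x_B+r_Bs\theta):=u_B+\alpha(s)f(\theta),\qquad\alpha(s):=\min\{s,s^{-d}\}.$$
Here $s<1$ if $B$ is bounded, and $s>1$ otherwise. The statement about means holds because $f$ has mean zero. Almost everywhere on $B$,
\begin{equation}\label{grad}
|\nabla\tilde u|^2=r_B^{-2}\big(\alpha'(s)^2f^2+\alpha(s)^2s^{-2}|\nabla f|^2\big).
\end{equation}

If $u$ is $A$-Lipschitz, then $|f|$ and $|\nabla f|$ are at most $2Ar_B$. So $\tilde u$ is $O(A)$-Lipschitz along every segment in $\overline B$, and it agrees with $u$ on $\partial B$. Cutting an arbitrary segment at its first and last points in $K$, we find that $\tilde u$ is $O(A)$-Lipschitz on $\RR^d$.

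Integrate \eqref{grad} and use the Poincar\'e inequality $\int f^2\le\int|\nabla f|^2$ on $S^{d-1}$. This gives
$$\int_B|\nabla\tilde u|^2dx\ll r_B^{d-2}\int_{S^{d-1}}|\nabla f|^2=\cE_B(u).$$
Since $|K|=0$, summing over $B$ finishes the proof.
\end{proof}

\begin{prop}\label{upper}
For every packing, every bounded open $V\subset\RR^d$ and every $\ell>0$,
$$N(V,\ell^{-2})\ll\ell^{-d}\,\big|(V\cap K)[\ell]\big| .$$
In particular, the operators $L_U$ have discrete spectrum.
\end{prop}

\begin{proof}
We first show that, uniformly over all packings,
\begin{equation}\label{cube}
N(Q_2,\kappa)\ll_\kappa1\qquad(\kappa\ge1).
\end{equation}
By \eqref{var}, it is enough to impose $O_\kappa(1)$ linear conditions on $u\in\cD(Q_2)$ which force $\kappa\|u\|^2\le\cE(u)$. Only the members other than half-spaces whose boundary meets $Q_2$ contribute to either side. Put $\eta=1/(2\sqrt\kappa)$. Call such a member \emph{small} if it is bounded and $r_B\le\eta$, and \emph{large} otherwise.

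At most one large member is unbounded. Each of the others contains a ball of radius $\eta$ lying in $Q_4$. So there are $O_\kappa(1)$ large members. For each of them, $O_\kappa(1)$ linear conditions ensure that
\begin{equation}\label{large}
\kappa\,r_B\int u^2d\sigma_B\le\tfrac12\cE_B(u).
\end{equation}
Indeed, if $r_B\le10\sqrt d$, we make $u|_{\partial B}$ orthogonal to the spherical harmonics of degree less than $\sqrt{200d\kappa}$. If $r_B>10\sqrt d$, then $\partial B\cap Q_2$ lies in the graph of a $1$-Lipschitz function over a $(d-1)$-dimensional ball of radius $2\sqrt d$. We view $u|_{\partial B}$ as a function on that ball vanishing at the boundary, and make it orthogonal to the first $O_\kappa(1)$ Dirichlet eigenfunctions.

A small member lies in $Q_4$. By the Poincar\'e inequality on $\partial B$ and Lemma \ref{ext}, it satisfies
\begin{equation}\label{small}
\begin{aligned}
\kappa\,r_B\int u^2d\sigma_B&=\kappa\,r_B\int(u-u_B)^2d\sigma_B+\kappa d\,|B|\,u_B^2\\
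&\le\tfrac14\cE_B(u)+\kappa d\int_B\tilde u^2dx .
\end{aligned}
\end{equation}
Finally, we make $\tilde u$ orthogonal to the first $O_\kappa(1)$ Neumann eigenfunctions of $Q_4$. By Lemma \ref{ext}, we can arrange in this way that
$$\kappa d\int_{Q_4}\tilde u^2dx\le\tfrac12\cE(u).$$
Adding \eqref{large} and \eqref{small} over all members now gives $\kappa\|u\|^2\le\cE(u)$. This proves \eqref{cube}.

For the proposition we may assume $\ell=1$, by \eqref{scale}. Fix a smooth $\chi$ supported in $Q_2$ with $\sum_{v\in\ZZ^d}\chi(x-v)^2=1$. By Lemma \ref{ims} and \eqref{cube}, $N(V,1)$ is at most a constant times the number of $v\in\ZZ^d$ for which $v+Q_2$ meets $V\cap K$. Choose a point of $V\cap K$ in each such cube. The unit balls around these points have bounded overlap and lie in $(V\cap K)[1]$, which gives the stated bound.
\end{proof}

\subsection{Window counts as functions on $\Gamma\bs G$}
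Now let $\cP$ be Kleinian. The function $F_R$ of \eqref{defF} is left $\Gamma$-invariant, right $M$-invariant and nondecreasing in $R$. By \eqref{scale},
\begin{align}
F_R(ga_t)&=\int_MN_{g^{-1}\cP}(kQ_{e^{-t}R},e^{2t})\,dk,\label{flow}\\
F_R(n_za_t)&=\int_MN_\cP(z+\ell kQ_R,\ell^{-2})\,dk,\qquad\ell=e^{-t}.\label{zoom}
\end{align}
Formula \eqref{zoom} links the spectrum to the horospheres. Define
$$\Psi_R(g):=\one\{g^{-1}\Lambda\cap D(0,R)\ne\emptyset\}.$$
This is the indicator function of an open subset of $\Gamma\bs G/M$. Proposition \ref{upper} gives the domination
\begin{equation}\label{dom}
0\le F_R\ll_R\Psi_{dR}.
\end{equation}

\begin{lem}\label{semi}
The integrand in \eqref{defF} is lower semicontinuous in $(g,k)$, and $F_R$ is lower semicontinuous. If $g\infty$ lies on no sphere of $\cP$, then for every $s>1$,
$$\limsup_{g'\to g}F_R(g')\le F_{s^2R}(ga_{\log s}).$$
\end{lem}

\begin{proof}
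Write $\cQ=g^{-1}\cP$ and $h=(g')^{-1}g$, so that $(g')^{-1}\cP=h\cQ$.

Suppose $N_\cQ(kQ_R,1)\ge j$. A $j$-dimensional negative definite subspace has compact support, and it remains negative definite if the spectral parameter is lowered slightly. So $N_\cQ(V,1/s)\ge j$ for some $s>1$ and some open $V$ whose closure lies in $kQ_R$ and avoids the hyperplanes of $\cQ$. If $(g',k')$ is close to $(g,k)$, then $hV\subset k'Q_R$, and Lemma \ref{perturb} gives $N_{h\cQ}(k'Q_R,1)\ge j$. Thus the integrand is lower semicontinuous. By Fatou's lemma, so is $F_R$.

If $g\infty$ lies on no sphere of $\cP$, then $\cQ$ has no hyperplane. For $g'$ close to $g$ we have $kQ_R\subset h(kQ_{sR})$ for all $k\in M$. Lemma \ref{perturb}, applied with the closure of $D(0,dsR)$ as the compact set, gives
$$N_{h\cQ}(kQ_R,1)\le N_\cQ(kQ_{sR},s^2)$$
for all $k$. Integrate over $k$ and use \eqref{flow}.
\end{proof}

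\section{Conformal measures}\label{measures}

Let $\beta_\xi(x,y)$ be the limit of $\dist_\HH(x,x')-\dist_\HH(y,x')$ as $x'\to\xi$. The Patterson--Sullivan density of $\Gamma$ is a family of finite measures $\nu_x$, $x\in\HH$, with support $\Lambda$, such that
$$\gamma_*\nu_x=\nu_{\gamma x},\qquad d\nu_x(\xi)=e^{-\delta\beta_\xi(x,y)}d\nu_y(\xi).$$
It is unique up to a scalar, and the product $c\,w$ in Theorem \ref{weyl} does not depend on that scalar. On $\RR^d$ we put
$$dw(z):=(1+|z|^2)^\delta\,d\nu_o(z),\qquad dm_o(z):=(1+|z|^2)^{-d}\,dz .$$
A unit tangent vector $v$ with base point $x$ is determined by its forward and backward endpoints $v^\pm$ and by $s=\beta_{v^-}(o,x)$. In these coordinates,
\begin{align*}
d\bms&=e^{\delta\beta_{v^+}(o,x)+\delta\beta_{v^-}(o,x)}\,d\nu_o(v^+)\,d\nu_o(v^-)\,ds,\\
d\br&=e^{d\beta_{v^+}(o,x)+\delta\beta_{v^-}(o,x)}\,dm_o(v^+)\,d\nu_o(v^-)\,ds .
\end{align*}
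Both descend to Radon measures on $X:=\Gamma\bs G/M$. The support of $\br$ consists of the classes of those $g$ with $g\infty\in\Lambda$. Its definition also shows that
\begin{equation}\label{quasi}
\int\psi(ga_t)\,d\br(g)=e^{(\delta-d)t}\,\br(\psi).
\end{equation}
Sullivan \cite{Su84} proved that $|\bms|<\infty$, that $\nu_o$ has no atoms, and that $\Gamma$ acts ergodically on $(\Lambda\times\Lambda,\nu_o\otimes\nu_o)$. See also \cite{Ro03}.

\begin{lem}\label{null}
Every sphere of $\cP$ is $\nu_o$-null. Hence, for $\br$-almost every $g$, the point $g\infty$ lies on no sphere of $\cP$.
\end{lem}

\begin{proof}
Suppose $\nu_o(S)>0$ for a sphere $S$ of $\cP$. The set $Z=\bigcup_{B\in\cP}\partial B\times\partial B$ is then $\Gamma$-invariant and of positive measure, so it has full measure.

Since $\Lambda\ne S$ and $\Lambda$ is the smallest nonempty closed invariant set, there is $\gamma\in\Gamma$ with $\gamma S\ne S$. The set $S\times\gamma S$ has positive measure. But if a pair in this set belongs to $Z$, then one of its two points is a point of tangency of two spheres. There are only countably many such points, and $\nu_o$ has no atoms. This is a contradiction.
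\end{proof}

We record two further facts. First, replace $\cP$, $\Gamma$ and $\nu_x$ by $h\cP$, $h\Gamma h^{-1}$ and $h_*\nu_{h^{-1}x}$, where $h\in G$. Then $F_R$, $\br$ and $\bms$ are all transported by $h$. So $\br(F_R)/|\bms|$ is unchanged, while $w$ becomes $h_*(|h'|^\delta w)$. Hausdorff measure $\cH^\delta$ transforms by the same rule.

Second, if all cusp ranks are at most $\delta$, then $w$ is a positive multiple of $\cH^\delta|_\Lambda$. If some cusp rank exceeds $\delta$, then $\cH^\delta(\Lambda)=0$. See \cite{Su84,SV95,Si16}. As $d-1\le\delta<d$, the second case occurs exactly when there is a cusp of rank $d$.

Together, these facts reduce the last sentence of Theorem \ref{weyl} to the rest of that theorem.

\section{Equidistribution of expanding horospheres}\label{equi}

In this section we prove Theorem \ref{window}. Fix a bounded Borel set $E\subset\RR^d$, and define measures on $X$ by
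$$\omega_t(\psi):=e^{(d-\delta)t}\int_E\psi(n_za_t)\,dz,\qquad\omega(\psi):=\frac{w(E)\,\br(\psi)}{|\bms|}.$$
Our input from ergodic theory is the following result.

\begin{thm}[Roblin {\cite[p.~52]{Ro03}}; Oh--Shah {\cite[Theorem 1.8 and Section 3]{OS13}}]\label{roblin}
Let $\Gamma$ be non-elementary and geometrically finite. If $w(\partial E)=0$, then $\omega_t(\psi)\to\omega(\psi)$ as $t\to\infty$, for every $\psi\in C_c(X)$.
\end{thm}

\subsection{The dominating function}
With $\ell=e^{-t}$ we have
$$\omega_t(\Psi_R)=\ell^{\delta-d}\,\big|E\cap\Lambda[R\ell]\big| .$$
We show that this stays bounded, and that none of it escapes into the cusps.

\begin{lem}\label{tight}
For every $R>0$ we have $\sup_{t\ge0}\omega_t(\Psi_R)<\infty$. For every $\epsilon>0$ there is a compact set $Y\subset X$ with
$$\sup_{t\ge0}\omega_t(\Psi_R\one_{X\setminus Y})\le\epsilon .$$
\end{lem}

\begin{proof}
Implied constants here may depend on $\Gamma$, $E$ and $R$. Choose $L$ with $E\subset D(0,L)$, and let
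$$\Omega:=\{(z,y):|z|\le L+1,\ 0<y\le1,\ \dist(z,\Lambda)\le Ry\}.$$
A point $(z,y)\in\Omega$ is within hyperbolic distance $R$ of a point $(\xi,y)$ with $\xi\in\Lambda$ and $|\xi|\ll1$. There is $\xi'\in\Lambda$ with $|\xi-\xi'|\asymp1$, and $(\xi,y)$ is at bounded distance from the geodesic joining $\xi$ to $\xi'$. Hence $\Omega\subset\cC_\rho$ for some $\rho$. Moreover
$$\dist_\HH(o,(z,y))\le\log(1/y)+O(1)\qquad\text{on }\Omega .$$

Let $I$ be the set of $p$ for which $H_p$ meets $E\times(0,1]$. The horoballs are disjoint, so only finitely many $p\in I$ have $p=\infty$ or $s_p>1$. After shrinking all horoballs by the same amount, we may assume that there are none. For $p\in I$, the top point $(p,s_p)$ of $H_p$ then lies in $\Omega\cap\cC_{\rho,0}$.

By (G3), every point of $\cC_{\rho,0}$ is at bounded distance from $\Gamma o$. Let $0<y\le1$. By (G1), the points of $\Omega\cap\cC_{\rho,0}$ with height in $(y/2,y]$ are covered by $O(y^{-\delta})$ hyperbolic balls of bounded radius. Their projection to $\RR^d$ is thus covered by $O(y^{-\delta})$ Euclidean balls of radius $O(y)$. This has two consequences:
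\begin{gather}
\big|\{z\in E:(z,\ell)\in\Omega\cap\cC_{\rho,0}\}\big|\ll\ell^{d-\delta},\label{thick}\\
\#\{p\in I:y/2<s_p\le y\}\ll y^{-\delta}.\label{count}
\end{gather}
For \eqref{count} we also used that the points counted are more than $y/2$ apart.

By \eqref{horo}, the slice of $H_p(T)$ at height $\ell$ is empty unless $s_p>e^T\ell$, and it lies in a ball of radius $(e^{-T}s_p\ell)^{1/2}$. Sum \eqref{count} over dyadic ranges, using $\delta>d/2$ from (G2). For all $T\ge0$ we obtain
\begin{equation}\label{thin}
\Big|\Big\{z\in E:(z,\ell)\in\bigcup_pH_p(T)\Big\}\Big|\ll\sum_{p\in I,\ s_p>e^T\ell}(e^{-T}s_p\ell)^{d/2}\ll e^{-\delta T}\ell^{d-\delta}.
\end{equation}

If $z\in E$ and $\Psi_R(n_za_t)=1$, then $(z,\ell)\in\Omega$. So the first assertion follows from \eqref{thick} and from \eqref{thin} with $T=0$. For the second, let $Y$ be the set of vectors based in $\Gamma\bs\cC_{\rho,T}$. It is compact by (G3), and \eqref{thin} gives $\omega_t(\Psi_R\one_{X\setminus Y})\ll e^{-\delta T}$. Take $T$ large.
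\end{proof}

\subsection{Dominated test functions}
The next statement plays the role of the domination principle in \cite[Section 5]{Zh17}.

\begin{prop}\label{dominated}
Let $F$ be a Borel function on $X$ with $0\le F\le C\Psi_R$ for some $C$ and $R$. Then $\br(F)<\infty$. If $F$ is continuous $\br$-almost everywhere and $w(\partial E)=0$, then $\omega_t(F)\to\omega(F)$.
\end{prop}

\begin{proof}
Suppose $w(\partial E)=0$. Since $\Psi_R$ is the indicator function of an open set, Theorem \ref{roblin} and Lemma \ref{tight} give
$$\omega(\Psi_R)\le\liminf_{t\to\infty}\omega_t(\Psi_R)<\infty .$$
Taking for $E$ a suitable ball with $w(E)>0$, we get $\br(\Psi_R)<\infty$. Hence $\br(F)<\infty$.

Let $\epsilon>0$. Choose $Y$ as in Lemma \ref{tight}, and enlarge it so that also $\omega(\Psi_R\one_{X\setminus Y})\le\epsilon$. Take $\chi\in C_c(X)$ with $\one_Y\le\chi\le1$. The function $\chi F$ is bounded, compactly supported and continuous $\omega$-almost everywhere. So $\omega_t(\chi F)\to\omega(\chi F)$, by Theorem \ref{roblin} and the portmanteau theorem. The remainder $(1-\chi)F$ has integral at most $C\epsilon$ against $\omega$ and against each $\omega_t$, $t\ge0$. Let $\epsilon\to0$.
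\end{proof}

\subsection{Completing the proof of Theorem \ref{window}}
By \eqref{dom} and Proposition \ref{dominated}, the function $\Phi(R):=\br(F_R)$ is finite. It is nondecreasing, so it has at most countably many discontinuities. Let $R$ be a point of continuity.

Let $F_R^*\ge F_R$ be the upper semicontinuous envelope of $F_R$. By Lemmas \ref{semi} and \ref{null}, for each $s>1$ we have $F_R^*(g)\le F_{s^2R}(ga_{\log s})$ for $\br$-almost every $g$. By \eqref{quasi},
$$\br(F_R^*)\le s^{\delta-d}\,\Phi(s^2R).$$
Letting $s\to1$ gives $\br(F_R^*)\le\br(F_R)$. So $F_R^*=F_R$ almost everywhere. Since $F_R$ is lower semicontinuous, it is continuous at every point where this equality holds. Proposition \ref{dominated} now applies to $F_R$, and Theorem \ref{window} follows. \qed

\section{Eigenvalues and eigenfunctions}\label{final}

\subsection{Weyl's law}
We first compare the counting function with the average of the window counts.

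\begin{prop}\label{slide}
Let $\cP$ be Kleinian, let $V\subset\RR^d$ be bounded and open, and put $U=V\cap\Lambda$. Let $R\ge1$, $\ell=e^{-t}$ and $\lambda=\ell^{-2}$. Suppose that $E^-$ and $E^+$ are bounded Borel sets with $E^-[dR\ell]\subset V$ and $U[dR\ell]\subset E^+$. Then, for a constant $C$ depending only on $d$,
\begin{align*}
N(U,\lambda)&\ge(R\ell)^{-d}\int_{E^-}F_R(n_za_t)\,dz,\\
N\big(U,(1-CR^{-2/3})\lambda\big)&\le(R\ell)^{-d}\int_{E^+}F_R(n_za_t)\,dz+CR^{-2/3}\ell^{-d}\,|U[\ell]| .
\end{align*}
\end{prop}

\begin{proof}
Let $k\in M$ and $y\in\ell kQ_R$, and consider the grid $Z=y+R\ell k\ZZ^d$. The cubes $W_z=z+\ell kQ_R$, $z\in Z$, are disjoint. The complement $\Sigma$ of their union is a union of hyperplanes, which we call walls. For a Borel function $f\ge0$, the mean over $y$ of $\sum_{z\in Z}f(z)$ is $(R\ell)^{-d}\int f$. By \eqref{zoom}, it follows that for any Borel set $E$, the mean over $y$ and $k$ of
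$$\sum_{z\in Z\cap E}N(W_z,\lambda)\qquad\text{is}\qquad(R\ell)^{-d}\int_EF_R(n_za_t)\,dz .$$
The cubes with $z\in E^-$ lie in $V$. So additivity and monotonicity give the first inequality.

For the second, put $b=R^{1/3}$. Choose a smooth $\theta:\RR^d\to[0,\pi/2]$ that equals $0$ on $\Sigma[b\ell]$, equals $\pi/2$ outside $\Sigma[2b\ell]$, and has $|\nabla\theta|\ll(b\ell)^{-1}$. Lemma \ref{ims}, applied to $\sin\theta$ and $\cos\theta$, gives
$$N\big(V,(1-Cb^{-2})\lambda\big)\le\sum_{z\in Z}N(V\cap W_z,\lambda)+N\big(V\cap\Sigma[3b\ell],\lambda\big).$$
A term of the sum vanishes unless $W_z$ meets $U$, which forces $z\in E^+$. It is in any case at most $N(W_z,\lambda)$. By Proposition \ref{upper}, the last term is
$$\ll\ell^{-d}\,\big|U[\ell]\cap\Sigma[4b\ell]\big| .$$
A given point of $\RR^d$ lies in $\Sigma[4b\ell]$ for a proportion at most $8db/R$ of the values of $y$. Average over $y$ and $k$, and note that $b/R=b^{-2}=R^{-2/3}$.
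\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
Put $c_R=\br(F_R)/(R^d|\bms|)$, and let $R$ be large and outside the exceptional set of Theorem \ref{window}. Let $U=V\cap\Lambda$ with $V$ bounded and open.

Take for $E^-$ a small open neighborhood of a compact subset of $V$, and for $E^+$ a small open neighborhood of $\overline U$. The $\epsilon$-neighborhoods of a set have disjoint boundaries, so we can arrange that $w(\partial E^\pm)=0$. We can also make $w(E^-)$ as close as we like to $w(U)$, and $w(E^+)$ as close as we like to $w(\overline U)$. The hypotheses of Proposition \ref{slide} hold for all large $t$. By Lemma \ref{tight}, there is a constant $A=A(U)$ with $|U[\ell]|\le A\ell^{d-\delta}$ for $\ell\le1$.

Multiply the inequalities of Proposition \ref{slide} by $\lambda^{-\delta/2}=e^{-\delta t}$ and apply Theorem \ref{window}. Write $\underline N(U)$ and $\overline N(U)$ for the lower and upper limits of $\lambda^{-\delta/2}N(U,\lambda)$. We obtain
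\begin{equation}\label{sandwich}
c_R\,w(U)\le\underline N(U),\qquad(1-CR^{-2/3})^{\delta/2}\,\overline N(U)\le c_R\,w(\overline U)+CAR^{-2/3}.
\end{equation}
In particular $\overline N(U)<\infty$.

First choose $U$ with $0<w(U)=w(\overline U)$, and let $R\to\infty$ through non-exceptional values. Then
$$w(U)\limsup_Rc_R\le\underline N(U)\le\overline N(U)\le w(U)\liminf_Rc_R .$$
So $c_R$ tends to a finite limit $c$ along these values, and $c_R\le c$ for each of them. As $R^dc_R$ is monotone, $c_R\to c$ without restriction on $R$. Returning to \eqref{sandwich}, we find that for every bounded, relatively open $U$,
\begin{equation}\label{both}
c\,w(U)\le\underline N(U)\le\overline N(U)\le c\,w(\overline U).
\end{equation}
This gives the asymptotic formula when $w(\overline U\setminus U)=0$.

It remains to prove that $c>0$. By Lemma \ref{null} there is $g$ such that $g\infty$ lies in $\Lambda$ but on no sphere. For the packing $g^{-1}\cP$, take any $u\in\cD(\RR^d)$ with $\|u\|\ne0$, and choose $t$ with $\cE(u)<e^{2t}\|u\|^2$. By \eqref{flow}, $F_R(ga_t)\ge1$ for all large $R$. The function $F_R$ is lower semicontinuous, and $ga_t$ lies in the support of $\br$. So $c_R>0$ for all large $R$, and therefore $c>0$.

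The statement about Hausdorff measure was reduced to this one in Section \ref{measures}.
\end{proof}

\subsection{Distribution of eigenfunctions}
We now prove Theorem \ref{eigen}. Put $c_1=c/(1+\delta/2)$, and consider the measures
$$\tau_\lambda:=\lambda^{-1-\delta/2}\sum_j(\lambda-\lambda_j)_+\,\varphi_j^2\,\mu .$$
The total mass of $\tau_\lambda$ is $\lambda^{-1-\delta/2}\int_0^\lambda N(\Lambda,s)\,ds$. By Theorem \ref{weyl} it tends to $c_1w(\Lambda)$.

Let $U\subset\Lambda$ be relatively open. Let $\psi_i$ be an orthonormal basis of eigenfunctions of $L_U$, with eigenvalues $\kappa_i$. Extended by zero, each $\psi_i$ lies in the form domain of $L_\Lambda$, so $\kappa_i=\sum_j\lambda_j\langle\psi_i,\varphi_j\rangle^2$. Jensen's inequality gives
$$(\lambda-\kappa_i)_+\le\sum_j(\lambda-\lambda_j)_+\langle\psi_i,\varphi_j\rangle^2 .$$
Sum over $i$, and use $\sum_i\langle\psi_i,\varphi_j\rangle^2=\int_U\varphi_j^2\,d\mu$. This yields
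$$\tau_\lambda(U)\ge\lambda^{-1-\delta/2}\int_0^\lambda N(U,s)\,ds .$$
By \eqref{both}, $\liminf\tau_\lambda(U)\ge c_1w(U)$. Since this holds for all open $U$ and the total masses converge, $\tau_\lambda$ converges weakly to $c_1w$.

Let $f\ge0$ be continuous. The function $n_f(\lambda)=\sum_{\lambda_j<\lambda}\int f\varphi_j^2\,d\mu$ is nondecreasing, and
$$\lambda^{-1-\delta/2}\int_0^\lambda n_f(s)\,ds=\tau_\lambda(f)\longrightarrow c_1\int f\,dw .$$
Bound $n_f(\lambda)$ between its means over $[(1-\epsilon)\lambda,\lambda]$ and $[\lambda,(1+\epsilon)\lambda]$. Letting $\lambda\to\infty$ and then $\epsilon\to0$, we get $\lambda^{-\delta/2}n_f(\lambda)\to c\int f\,dw$. Dividing by the case $f=1$ proves the theorem for $f\ge0$, and the general case follows by linearity. \qed

\subsection{Arbitrary packings}
Finally we prove Theorem \ref{general}. The upper bound is Proposition \ref{upper}. For the lower bound we need a test function near every point of $K$. The measure $\mu$ need not be doubling, because a ball gains a great deal of mass when it first reaches a large sphere. The next lemma shows that this can happen only rarely.

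\begin{lem}\label{bump}
There is a constant $A\ge1$, depending only on $d$, such that
$$N\big(D(x,8\ell),A\ell^{-2}\big)\ge1$$
for every bounded packing, every $x\in K$ and every $0<\ell\le r_0$.
\end{lem}

\begin{proof}
By \eqref{scale} we may assume $\ell=1$, so that $r_0\ge1$. For $1\le j\le7$, let $\rho_j$ be the maximum of $1$ and the radii of the spheres that meet $D(x,j)$. We claim that
\begin{equation}\label{mass}
\mu(D(x,j))\ll\rho_j\ll\mu(D(x,j+1)).
\end{equation}

For the first bound, the spheres of radius less than $1$ contribute at most $d\,|D(x,j+2)|$. Only $O(1)$ other spheres meet $D(x,j)$, and each has area $O(1)$ inside it.

For the second bound, suppose first that a sphere of radius at least $1/2$ meets $D(x,j)$. The largest such sphere has radius at least $\rho_j/2$, and it has area $\gg1$ inside $D(x,j+1)$. Now suppose there is no such sphere, so that $\rho_j=1$. Since $x\in K$, every member that meets $D(x,j)$ has a boundary point in $D(x,j)$. It is therefore a ball of radius less than $1/2$, whose closure lies in $D(x,j+1)$. These balls cover almost all of $D(x,j)$, so $\mu(D(x,j+1))\ge d\,|D(x,j)|$. This proves \eqref{mass}.

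Next we show that $\rho_{j+2}\le50\rho_j$ for some $j\in\{1,3,5\}$. Otherwise $50<\rho_3<\rho_5<\rho_7$, so three distinct spheres of radius greater than $50$ meet $D(x,7)$. The corresponding members contain disjoint balls of radius $50$ with centers in $D(x,57)$. But among three points in a ball of radius $57$, two are at distance at most $57\sqrt3<100$. This is a contradiction.

For such a $j$, let $u(y)=(j+2-|y-x|)_+$. By \eqref{mass},
$$\cE(u)\le\mu(D(x,j+2))\ll\rho_{j+2}\ll\rho_j\ll\mu(D(x,j+1))\le\|u\|^2 .$$
The lemma follows from \eqref{var}.
\end{proof}

Let $0<\ell\le r_0$ and $\ell'=\sqrt A\,\ell$. Suppose $\ell'\le r_0$, and choose a maximal $16\ell'$-separated subset of $K$, with $n$ points. The balls of radius $8\ell'$ around these points are disjoint, so Lemma \ref{bump} gives $N(K,\ell^{-2})\ge n$. The balls of radius $17\ell'$ around them cover $K[\ell]$, so $n\gg\ell^{-d}|K[\ell]|$.

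If instead $\ell'>r_0$, then $\ell^{-d}|K[\ell]|\ll1$, while $N(K,\ell^{-2})\ge1$ because the constant function has eigenvalue $0$. This completes the proof of Theorem \ref{general}. \qed

\end{document}
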